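\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\title{The Problems of Thomson and Tammes\\ for the Kerdock Configurations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\startproof{{\bf {\medskip}{\noindent}Proof: }}
\def\endproof{$\spadesuit$ \newline}
\def\R{\mathbb{R}}

\begin{document}
\maketitle

\begin{abstract}
When $n$ is a power of $4$, the Kerdock code gives a configuration of
$n(n+2)$ points on the unit sphere in $\R^n$. We prove that this
configuration globally minimizes the Coulomb ($1/r^{n-2}$) energy once
$n$ is large. The same holds for every power law whose exponent is at
least $C\sqrt n\log n$. We also prove that the configuration is an
optimal packing for all $n\ge 4096$. Together with the five known cases,
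this shows that the spherical and the binary Kerdock codes are optimal in
every length $4^m\ge16$. We describe all the optimizers, and our proofs
use no computer.
\end{abstract}

\section{Introduction}

\subsection{Background}

Let $X$ be a set of $N$ points on the unit sphere $S^{n-1}\subset\R^n$.
For $s>0$, its power law energy is
\begin{equation}
{\cal E}_s(X)=\sum_{x\ne y}\frac{1}{|x-y|^s},
\end{equation}
where the sum runs over ordered pairs. The exponent $s=n-2$ gives the
Coulomb potential of $\R^n$. Minimizing that energy is {\it Thomson's
problem\/}. The limiting case $s=\infty$, in which one maximizes the
least distance, is {\it Tammes' problem\/}.

Nearly all the known solutions of Thomson's problem have one of two origins.
\begin{itemize}
\item Linear programming bounds, introduced for energy by Yudin
[{\bf Y}], settle the cases in which they happen to be exact. Cohn and
Kumar [{\bf CK}] treated in this way all the {\it sharp configurations\/}
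and the $600$-cell. The known infinite families of this kind are the
polygons, the simplices, the cross polytopes, and a family with about
$n^{4/3}$ points.
\item When linear programming is not exact, the cases have been settled
one at a time, by computer. Schwartz did this for $5$ points on $S^2$
[{\bf S1}], and later located the phase transition in the exponent
[{\bf S2}]. For $7$ and $8$ points see [{\bf Sh}] and [{\bf KLT}]. The
three-point bounds of [{\bf BV}] and [{\bf CW}] have settled a few cases
in other spaces.
\end{itemize}

We treat an infinite family for which linear programming is not exact.
Throughout the paper
\begin{equation}
\alpha=1/\sqrt n.
\end{equation}
Two orthonormal bases are {\it unbiased\/} if all inner products between
them are $\pm\alpha$. A configuration has {\it Kerdock type\/} if it
consists of $n/2+1$ mutually unbiased orthonormal bases of $\R^n$ and
their negatives. It then has $n(n+2)$ points.

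Such configurations exist whenever $n=4^m$. They come from Kerdock's
binary code [{\bf K}], which has length $n$, minimum distance
$(n-\sqrt n)/2$ and $n^2$ words. One writes the words as vectors with
entries $\pm\alpha$ and adds the $2n$ vectors $\pm e_i$. See
[{\bf CCKS}]. Here is what was known about their optimality.
\begin{itemize}
\item Among {\it centrally symmetric\/} configurations they are optimal,
by linear programming in projective space. See [{\bf L}], [{\bf CCKS}]
and [{\bf CK}]. Their status among all configurations is discussed in
[{\bf ABS}].
\item Without central symmetry, Levenshtein's bound [{\bf L}] allows
$n^2+\frac12 n^{3/2}+O(n)$ points with inner products at most $\alpha$.
\item Cohn, de Laat and Leijenhorst [{\bf CLL}] solved semidefinite
programs exactly to prove that the configurations are optimal packings
for $n=16,64,256,1024$. They deduced that the binary codes of lengths
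$64,256,1024$ are optimal. For $n=16$ they also proved that the
configuration minimizes every completely monotonic energy.
\end{itemize}
The paper [{\bf CLL}] is the closest earlier work. As far as we know,
the packing problem was open for every $4^m>1024$, and Thomson's problem
for every $4^m>16$.

\subsection{Results}

With $N=n(n+2)$, a configuration of Kerdock type has energy
\begin{equation}
M_s=N\bigg(\frac1{2^s}+\frac{2n-2}{2^{s/2}}
+\frac{n^2/2}{(2-2\alpha)^{s/2}}+\frac{n^2/2}{(2+2\alpha)^{s/2}}\bigg).
\end{equation}

\begin{theorem}[Energy]
\label{energy}
There is an absolute constant $C$ with the following property. If
$n\ge C$ and $s\ge C\sqrt n\log n$, then every set $X$ of $n(n+2)$ points
on $S^{n-1}$ satisfies ${\cal E}_s(X)\ge M_s$. Equality holds if and only
if $X$ has Kerdock type.
\end{theorem}

The range includes $s=n-2$ when $n$ is large. So for all large $n=4^m$,
the solutions of Thomson's problem for $n(n+2)$ charges are exactly the
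configurations of Kerdock type.

\begin{theorem}[Packing]
\label{packing}
Let $n\ge4096$. Suppose that $X\subset S^{n-1}$ and that
$x\cdot y\le 1/\sqrt n$ for all distinct $x,y\in X$. Then
$|X|\le n(n+2)$. Equality holds if and only if $X$ has Kerdock type.
\end{theorem}

\begin{corollary}
\label{all}
Let $n=4^m$ with $m\ge2$. The Kerdock configuration solves Tammes'
problem for $n(n+2)$ points on $S^{n-1}$. The largest binary code of
length $n$ and minimum distance $(n-\sqrt n)/2$ has exactly $n^2$ words.
\end{corollary}

\startproof
For $m\le5$ these are the results of [{\bf CLL}] quoted above, together
with the classical optimality of the Nordstrom--Robinson code of length
$16$ [{\bf MS}]. Let $m\ge6$. By Theorem \ref{packing}, every set of
$n(n+2)$ points has an inner product that is at least $\alpha$. This
gives the first statement. The words of a binary code with the given
distance, written with entries $\pm\alpha$, have inner products at most
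$\alpha$. This stays true when we add the vectors $\pm e_i$. So there are
at most $n(n+2)-2n$ words.
\endproof

We do not compute the constant $C$. Also, we prove nothing about
exponents below $C\sqrt n\log n$, so we do not claim that these
configurations are universally optimal.

\subsection{Outline of the Proof}

The centrally symmetric case is known, so the task is to force central
symmetry. We call two points {\it partners\/} if they are nearly
antipodal. We then evaluate a positive definite kernel on $X$. Unlike a
linear programming kernel, ours is weighted according to how well each
point is partnered. A pair of partners $x,x'$ lowers the sum of the
kernel by about $4|x+x'|^2$, and a point without a partner lowers it by a
definite amount.

The other terms of the sum can be positive. To control them we group them
into blocks, formed from two pairs of partners or from one pair and one
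other point. Within a block the first order errors cancel or are absorbed
by the weights. The second order errors add up to at most
$(3.5+o(1))|x+x'|^2$ for each pair. Since $3.5<4$, only exact central
symmetry survives.

In \S\ref{prelim} we set up the tools. In \S\ref{packproof} and
\S\ref{energyproof} we prove the two theorems, each modulo one inequality
about blocks. We prove those inequalities in \S\ref{blocks}.

Three ingredients are standard: the rank bound in Lemma \ref{rank}, the
Perron--Frobenius argument in Lemma \ref{frame}, and the use of Hermite
interpolation as in [{\bf Y}] and [{\bf CK}]. The weights and the block
estimates are the new part.

\section{Kernels, Partners and Blocks}
\label{prelim}

We assume from now on that $n\ge4096$, so that $\alpha\le1/64$. Let
$X\subset S^{n-1}$ be finite. In a sum over pairs $(x,y)$ of points of
$X$, the letter $t$ stands for $x\cdot y$.

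\subsection{Positive Definite Kernels}

Define
\begin{equation}
A(t)=t^2-\alpha^2,\qquad c(t)=(t+\alpha)^2(t-\alpha),\qquad
w(t)=\max(-c(t),0),
\end{equation}
\begin{equation}
\phi(t)=t\,c(t)=A(t)^2+\alpha c(t).
\end{equation}
Thus $c=-w$ for $t\le\alpha$. We have $c(1)=\phi(1)=(1+\alpha)(1-\alpha^2)$
and $w(-1)=\phi(-1)=(1-\alpha)(1-\alpha^2)$. In particular
\begin{equation}
\label{ends}
\phi(1)+\phi(-1)=2(1-\alpha^2).
\end{equation}

Write $[h]$ for the matrix $(h(x\cdot y))_{x,y\in X}$. The matrices
$[t]$, $[A]$ and $[t^3-\frac{3}{n+2}t]$ are positive semidefinite,
because they are the Gram matrices of $x$ and of the traceless parts of
$x\otimes x$ and $x\otimes x\otimes x$. Since
$c=t^3+\alpha A-\alpha^2t$, we get
\begin{equation}
\label{cpos}
[c]\ \succeq\ \frac{2(n-1)}{n(n+2)}\,[t]\ \succeq\ 0.
\end{equation}

\begin{lemma}[Rank]
\label{rank}
We have
$$\sum_{x,y}A(t)^2\ge \frac{2(1-\alpha^2)|X|^2}{n(n+2)}.$$
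In case of equality, all nonzero eigenvalues of $[A]$ equal
$2|X|/(n(n+2))$.
\end{lemma}

\startproof
The matrix $[A]$ has trace $(1-\alpha^2)|X|$ and rank at most
$(n-1)(n+2)/2$. Apply Cauchy--Schwarz to its eigenvalues.
\endproof

Let $V$ be the matrix with entry $c(x\cdot y)$ when $x\ne y$ and
$x\cdot y>\alpha$, and with entry $0$ otherwise. Let $v$ be its operator
norm.

\begin{lemma}[Frame]
\label{frame}
The matrix $[c]$ has norm at most $2c(1)+2v$. For every $z\in\R^n$,
$$\sum_{y\in X}(z\cdot y)^2\le\big(c(1)+v\big)\frac{n(n+2)}{n-1}\,|z|^2.$$
\end{lemma}

\startproof
We have $[c]=c(1)I-[w]+V$, and $[w]$ and $V$ have nonnegative entries.
Let $u$ be a unit vector, and let $\bar u$ be its entrywise absolute
value. Then
$$u^T[c]u\le u^T[c]u+\bar u^T[c]\bar u\le 2c(1)+2v.$$
The second statement follows from (\ref{cpos}), because $[t]$ and
$\sum_y yy^T$ have the same norm.
\endproof

\subsection{Partners}

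Suppose that distinct points of $X$ have inner product less than $1/2$,
and fix $\rho_0\in(0,1/2]$. We call $x,x'\in X$ {\it partners\/} if
$|x+x'|<\rho_0$. Two partners of one point would be less than $1$ apart,
so a point has at most one partner.

We call $P=\{x,x'\}$ a {\it couple\/} and write
\begin{equation}
z_P=x+x',\qquad \rho=\rho_P=|z_P|,\qquad \tau=-x\cdot x'=1-\rho^2/2.
\end{equation}
A point with no partner is {\it single\/}. All its inner products are at
least $-1+\rho_0^2/2$.

On $[7/8,1]$ the derivative of $\tau\mapsto w(-\tau)$ lies in $[0,3]$.
Hence $w(-1)-w(-\tau)\le\frac32\rho^2$. We also have
$$A(-1)^2-A(-\tau)^2=(1-\tau^2)(1+\tau^2-2\alpha^2)
\ge\big(2-\tfrac32\rho^2-2\alpha^2\big)\rho^2.$$
These give the two estimates that we will use for couples:
\begin{equation}
\label{gain}
\phi(-\tau)-\phi(-1)\le-\big(2-2\alpha-\tfrac32\rho^2\big)\rho^2,
\end{equation}
\begin{equation}
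\label{leak}
c(1)-w(-\tau)\le2\alpha+\tfrac32\rho^2.
\end{equation}

\subsection{Blocks}

A {\it block\/} is a $2\times2$ or $2\times1$ array of real numbers. Its
{\it total\/} $\sigma$ is the sum of its entries. The {\it line sums\/}
of a $2\times2$ block are its two row sums and its two column sums. A
$2\times1$ block has one line sum, namely $\sigma$. We write $\sum_t$ and
$\sum_\ell$ for sums over the entries and over the line sums.

The inner products between distinct couples $P$ and $P'$ form a
$2\times2$ block. Its total is $z_P\cdot z_{P'}$. Its line sums are
$z_P\cdot y$ for $y\in P'$ and $z_{P'}\cdot x$ for $x\in P$. The inner
products between a couple $P$ and another point $y$ form a $2\times1$
block with total $z_P\cdot y$.

\section{The Packing Theorem}
\label{packproof}

In this chapter all inner products between distinct points are at most
$\alpha$, and $\rho_0=1/2$. Here is the inequality that we postpone to
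\S\ref{blocks}.

\begin{lemma}[Block Estimate I]
\label{block1}
If a $2\times2$ block has entries at most $\alpha$, and
$|\sigma|\le\alpha/7$, then
$$\sum_t\phi(t)\le\frac{|\sigma|}{4}\sum_t w(t)
+\sum_\ell\Big(\frac43\alpha^2\ell^2+\frac12\ell^4\Big).$$
\end{lemma}

\subsection{The Weights}

Call a couple {\it tight\/} if $\rho\le3\alpha$ and {\it loose\/}
otherwise. A point is {\it good\/} if it belongs to a tight couple, and
{\it bad\/} otherwise. Define $\xi_x>0$ by
\begin{equation}
\xi_x^2=\begin{cases}
\alpha+\rho^2/4&\text{if $x$ is in a tight couple,}\\
5\alpha+\rho&\text{if $x$ is in a loose couple,}\\
\alpha+7/8&\text{if $x$ is single.}
\end{cases}
\end{equation}
Our kernel is
\begin{equation}
K(x,y)=A(t)^2+\xi_x\xi_y\,c(t)=\phi(t)+(\xi_x\xi_y-\alpha)\,c(t).
\end{equation}
For $x\ne y$ it factors as
\begin{equation}
\label{factor}
K(x,y)=w(t)\,(\alpha-t-\xi_x\xi_y).
\end{equation}
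By (\ref{cpos}) and the Rank Lemma,
\begin{equation}
\label{lower}
\sum_{x,y}K(x,y)\ge\sum_{x,y}A(t)^2\ge\frac{2(1-\alpha^2)|X|^2}{n(n+2)}.
\end{equation}
We will bound the left side from above by $2(1-\alpha^2)|X|$.

\subsection{The Diagonal and the Partners}

Let $\Delta(x)=K(x,x)+K(x,x')-2(1-\alpha^2)$, where we omit the middle
term if $x$ is single.

\begin{lemma}
\label{diag}
If $x$ is good then $\Delta(x)\le-1.9\rho^2$. If $x$ is bad then
$\Delta(x)<0$.
\end{lemma}

\startproof
If $x$ is single then
$\Delta(x)=(1-\alpha^2)\big(\frac{15}8(1+\alpha)-2\big)<0$. Otherwise
(\ref{ends}), (\ref{gain}) and (\ref{leak}) give
$$\Delta(x)\le-\big(2-2\alpha-\tfrac32\rho^2\big)\rho^2
+(\xi_x^2-\alpha)\big(2\alpha+\tfrac32\rho^2\big).$$
For a tight couple this is at most
$(-2+\frac52\alpha+17\alpha^2)\rho^2\le-1.9\rho^2$. For a loose couple it
equals $\rho^2$ times
$$-2+8\alpha+\frac32\rho+\frac32\rho^2+\frac{2\alpha}\rho
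+\frac{8\alpha^2}{\rho^2}.$$
This function is convex in $\rho$. It is less than $-0.2$ at
$\rho=3\alpha$ and less than $-0.6$ at $\rho=1/2$.
\endproof

\subsection{The Remaining Terms}

Let $P$ be a tight couple, and set $\ell_y=z_P\cdot y$ for $y\in X$. The
Frame Lemma, with $v=0$, gives
\begin{equation}
\label{second}
\alpha^2\sum_y\ell_y^2\le(1+\alpha)(1+2\alpha^2)\rho^2\le1.02\,\rho^2.
\end{equation}
Call $y$ {\it exceptional\/} for $P$ if $|\ell_y|>\rho/4$.

\begin{lemma}
\label{exceptional}
The sum of $\ell_y^2$ over the exceptional points is at most
$\frac83\rho^2$. Also $\sum_y\ell_y^4\le0.58\rho^2$.
\end{lemma}

\startproof
We may assume that $\rho>0$. Put $b_y=\ell_y/\rho$. For the moment, sum
only over the points with $b_y>1/4$, and let $m=\sum b_y^2$. The vector
$\sum b_yy$ has component $m$ along $z_P$. So
$$m^2\le\Big|\sum b_yy\Big|^2\le m+\alpha\Big(\sum b_y\Big)^2
\le m+16\alpha m^2.$$
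Hence $m\le4/3$. The same holds for the points with $b_y<-1/4$, and this
proves the first statement.

We always have $|\ell_y|\le3\alpha$, and $|\ell_y|\le3\alpha/4$ unless
$y$ is exceptional. With (\ref{second}) this gives
$\sum_y\ell_y^4\le(\frac9{16}\cdot1.02+24\alpha^2)\rho^2\le0.58\rho^2$.
\endproof

Now we estimate $K(x,y)$ when $x$ and $y$ are distinct and are not
partners. Note that if $x$ lies in a couple $P$, then
\begin{equation}
\label{reflect}
t=z_P\cdot y-x'\cdot y\ \ge\ -\alpha-|z_P\cdot y|.
\end{equation}

\medskip\noindent
{\bf Two bad points:\/}
If $x$ is in a loose couple then $\alpha-t\le2\alpha+\rho\le\xi_x^2$, by
(\ref{reflect}). If $x$ is single then $\alpha-t\le\xi_x^2$ as well. The
same goes for $y$. So $\alpha-t\le\xi_x\xi_y$, and $K(x,y)\le0$ by
(\ref{factor}).

\medskip\noindent
{\bf A good point and a bad point:\/}
Let $x$ lie in the tight couple $P$ and let $y$ be bad. Then
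$\xi_x\xi_y\ge\sqrt8\,\alpha>\frac{11}4\alpha$. If $K(x,y)>0$, then
(\ref{factor}) and (\ref{reflect}) give
$$\tfrac34\alpha<-t-\alpha\le|\ell_y|\le3\alpha.$$
So $y$ is exceptional, $w(t)\le5\alpha\ell_y^2$, and
$K(x,y)\le5\alpha\ell_y^2\cdot\frac94\alpha\le12\alpha^2\ell_y^2$.

Each choice of $P$ and $y$ accounts for four ordered pairs. By Lemma
\ref{exceptional}, the terms involving $P$ add up to at most
$128\alpha^2\rho_P^2\le0.04\rho_P^2$.

\medskip\noindent
{\bf Two good points:\/}
Let $P$ and $P'$ be distinct tight couples. Their block has
$|\sigma|\le\rho_P\rho_{P'}\le9\alpha^2<\alpha/7$. For $x\in P$ and
$y\in P'$, Cauchy--Schwarz gives
$$\xi_x\xi_y-\alpha\ge\rho_P\rho_{P'}/4\ge|\sigma|/4.$$
By Block Estimate I, the sum of $K$ over $P\times P'$ is at most
$\sum_\ell(\frac43\alpha^2\ell^2+\frac12\ell^4)$.

When we sum over ordered pairs $(P,P')$, each line sum $z_P\cdot y$
occurs twice. By (\ref{second}) and Lemma \ref{exceptional}, the result
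is at most
$$\sum_{P\ \rm tight}\big(\tfrac83\cdot1.02+0.58\big)\rho_P^2
=3.3\sum_{P\ \rm tight}\rho_P^2.$$

\subsection{The End of the Proof}

Each couple has two points. So Lemma \ref{diag} and the three cases above
give
\begin{equation}
\label{upper}
\sum_{x,y}K(x,y)\le2(1-\alpha^2)|X|+\sum_{x\ \rm bad}\Delta(x)
-(3.8-3.34)\sum_{P\ \rm tight}\rho_P^2.
\end{equation}
Comparing this with (\ref{lower}), we get $|X|\le n(n+2)$.

Suppose that $|X|=n(n+2)$. Then (\ref{lower}) and (\ref{upper}) are
equalities. There are no bad points and every $\rho_P$ vanishes. So
$X=-X$ and $K=\phi$. The sum of $\phi(t)$ over the pairs with
$y\ne\pm x$ is therefore zero. For such pairs $|t|\le\alpha$ and
$$\phi(t)+\phi(-t)=2t^2(t^2-\alpha^2)\le0.$$
Hence all these inner products are $0$ or $\pm\alpha$.

Choose one point from each couple. Let $J$ be the matrix, indexed by the
chosen points, with entry $1$ for equal or orthogonal points and entry
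$0$ otherwise. The corresponding submatrix of $[A]$ is $I-J/n$. By the
Rank Lemma the eigenvalues of $[A]$ are $0$ and $2$, so those of this
submatrix are $0$ and $1$. Thus $J^2=nJ$.

It follows that each row of $J$ contains $n$ ones, and that orthogonal
points have identical rows. So the chosen points fall into orthonormal
bases, and these bases are mutually unbiased. Conversely, a configuration
of Kerdock type has $n(n+2)$ points. This proves Theorem \ref{packing}.

\section{The Energy Theorem}
\label{energyproof}

Put $N=n(n+2)$ and $k=s/2$. If Theorem \ref{energy} is false, there is a
sequence of counterexamples with
\begin{equation}
n\to\infty,\qquad k\alpha/\log n\to\infty.
\end{equation}
Each is a set $X$ of $N$ points, not of Kerdock type, with
${\cal E}_s(X)\le M_s$. We will show that $X$ does have Kerdock type far
along the sequence. The symbols $o$ and $O$ refer to this sequence.

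\subsection{Interpolation}

Let $f(t)$ be a positive multiple of $(1-t)^{-k}$. Define the measure
$$\nu=\delta_{-1}+(2n-2)\delta_0+\frac{n^2}2(\delta_\alpha+\delta_{-\alpha}).$$
Our hypothesis says that $\sum_{x\ne y}f(t)\le N\int f\,d\nu$.

The measure $\nu+\delta_1$ has mass $N$, and it annihilates $t$, $A$,
$t^3$ and $c$. Each of these four functions gives a positive semidefinite
matrix. So, if $h$ is a nonnegative combination of $1,t,A,t^3,c$, then
$\sum_{x\ne y}h(t)\ge N\int h\,d\nu$. For such $h$ we conclude that
\begin{equation}
\label{lp}
\sum_{x\ne y}(f-h)(t)\le N\int(f-h)\,d\nu.
\end{equation}

All derivatives of $f$ are positive on $[-1,1)$. So every divided
difference $f[t_0,\dots,t_j]$ is positive, and is increasing and convex
in each node. Define
\begin{equation}
F(t)=f[-\alpha,-\alpha,0,\alpha,t],\qquad
H(t)=f[-\alpha,-\alpha,\alpha,\alpha,t].
\end{equation}
We scale $f$ so that $F(\alpha)=H(0)=1$. Newton's interpolation formula
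gives
\begin{equation}
f=h_1+F\phi=h_2+HA^2.
\end{equation}
Here $h_1$ is a positive combination of $1$, $t+\alpha$, $(t+\alpha)^2$
and $t(t+\alpha)^2$. Likewise $h_2$ is a positive combination of $1$,
$t+\alpha$, $(t+\alpha)^2$ and $c$. Thus (\ref{lp}) applies to both.

\begin{lemma}
\label{steep}
Far along the sequence, $F'(\alpha)\ge k/3$ and
$$0<F(t)\le\frac{2}{k(\alpha-t)}\qquad\text{for }-1\le t<\alpha.$$
\end{lemma}

\startproof
Let $G(t)=f[-\alpha,-\alpha,0,t]$. Then
$$G(t)=\frac{f(t)-h_0(t)}{t(t+\alpha)^2},$$
where $h_0$ is the quadratic that interpolates $f$ at
$-\alpha,-\alpha,0$. The three Newton coefficients of $h_0$ are
$O(k^jf(0))$ for $j=0,1,2$. Also $f(\alpha)\ge\exp(k\alpha)f(0)$ and
$k\alpha\to\infty$. Hence $h_0^{(j)}(\alpha)=o(k^jf(\alpha))$, whereas
$f^{(j)}(\alpha)\sim k^jf(\alpha)$.

A derivative that falls on the denominator costs only a factor
$O(1/\alpha)=o(k)$. So
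$$G^{(j)}(\alpha)\sim k^jf(\alpha)/(4\alpha^3),\qquad j=0,1,2.$$
Since $G'(\alpha)=F(\alpha)=1$, we get $G(\alpha)\sim1/k$ and
$F'(\alpha)=G''(\alpha)/2\sim k/2$. Finally,
$F(t)=(G(\alpha)-G(t))/(\alpha-t)$ and $G>0$.
\endproof

\subsection{Separation Estimates}

The set $X$ may have inner products larger than $\alpha$. We first show
that the excess is small.

\begin{lemma}
\label{separation}
Distinct points of $X$ satisfy $t\le\alpha+2(\log N)/k=(1+o(1))\alpha$.
Moreover, the norm $v$ in the Frame Lemma is $o(1)$.
\end{lemma}

\startproof
Each term of the energy satisfies $f(t)\le N^2f(\alpha)$. So
$(1-t)/(1-\alpha)\ge1-2(\log N)/k$, which gives the first statement.

We have $\int A^2d\nu=1-\alpha^4$, and the Rank Lemma gives
$\sum_{x\ne y}A^2\ge N(1-\alpha^4)$. Multiply this inequality by $H(-1)$
and subtract it from (\ref{lp}) with $h=h_2$. The result is
$$\sum_{x\ne y}\big(H(t)-H(-1)\big)A(t)^2
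\le N(2n-2)\alpha^4\big(H(0)-H(-1)\big)\le2(n+2).$$
All terms on the left are nonnegative. For $t>\alpha$,
$$H(t)-H(-1)\ge H(\alpha)-H(0)=\alpha F'(\alpha)\ge k\alpha/3.$$
For the inner products $t>\alpha$ that occur in $X$ we also have
$c(t)^2=(t+\alpha)^2A(t)^2\le9\alpha^2A(t)^2$. So the squares of the
entries of $V$ add up to $O(1/(k\alpha))=o(1)$.
\endproof

By the Frame Lemma, $[c]$ now has norm at most $3$, and
\begin{equation}
\label{frame2}
\alpha^2\sum_y(z\cdot y)^2\le(1+o(1))|z|^2\qquad\text{for all }z\in\R^n.
\end{equation}

\subsection{The Weights}

Define
\begin{equation}
g(t)=t^3-3\alpha^2t,\qquad Q(t)=(1-F(t))\,\phi(t)+\alpha g(t).
\end{equation}
The odd term $\alpha g$ is invisible on a centrally symmetric
configuration. We include it because it gives $Q$ a local maximum near
$-\alpha$. Here is the second inequality that we postpone to
\S\ref{blocks}.

\begin{lemma}[Block Estimate II]
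\label{block2}
There is a constant $L\ge1$ such that, far along the sequence, every
block with entries in $[-1,\alpha+2(\log N)/k]$ satisfies
$$\sum_tQ(t)\le L|\sigma|\sum_tw(t)+\frac74\alpha^2\sum_\ell\ell^2.$$
\end{lemma}

Fix $\rho_0>0$ with $(\frac32+6L^2)\rho_0^2\le\frac1{20}$, and define
partners using this value. Put $\tau_0=1-\rho_0^2/2$. Let $B$ be the set
of single points. Define
\begin{equation}
\eta_x=\begin{cases}2L\rho_P&\text{if $x$ is in the couple $P$,}\\
\sqrt{\tau_0}&\text{if }x\in B.\end{cases}
\end{equation}

We have $[g]\succeq-\frac{6}{n(n+2)}[t]$, so $[c+g]\succeq0$ by
(\ref{cpos}). Since $\phi+\alpha g=A^2+\alpha(c+g)$, the Rank Lemma and
(\ref{ends}) give
$$\sum_{x,y}\big(\phi(t)+\alpha g(t)+\eta_x\eta_yc(t)\big)
\ge N\big(\phi(1)+\phi(-1)\big).$$
On the other hand, (\ref{lp}) with $h=h_1$ says that
$$\sum_{x\ne y}F(t)\phi(t)\le NF(-1)\phi(-1).$$
Subtract the second inequality from the first. Use the fact that $g$ is
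odd, and write $[c]=c(1)I-[w]+V$. We obtain
\begin{equation}
\label{master}
0\le\sum_x\big(\eta_x^2c(1)-Q(-1)\big)
+\sum_{x\ne y}\big(Q(t)-\eta_x\eta_yw(t)\big)+v\sum_x\eta_x^2.
\end{equation}

\subsection{The End of the Proof}

We sort the terms of (\ref{master}) into four groups. Note that
$F(-1)=o(1)$ and $Q(-1)=1-o(1)$.

\medskip\noindent
{\bf Terms within a couple:\/}
Let $x$ lie in a couple. Its diagonal term and the term for $(x,x')$ add
up to
$$\eta_x^2\big(c(1)-w(-\tau)\big)+Q(-\tau)-Q(-1).$$
Since $F$ is increasing and $\phi(-\tau)>0$,
$$Q(-\tau)-Q(-1)\le(1-F(-1))\big(\phi(-\tau)-\phi(-1)\big)+O(\alpha)\rho^2.$$
By (\ref{gain}), (\ref{leak}) and the choice of $\rho_0$, the sum is at
most
$$\big(-2+(\tfrac32+6L^2)\rho^2+o(1)\big)\rho^2\le-1.9\rho^2.$$
So each couple contributes at most $-3.8\rho_P^2$.

\medskip\noindent
{\bf Terms within $B$:\/}
Each diagonal term equals $\tau_0-1+o(1)$. For distinct $x,y\in B$ we
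claim that
$$(1-F(t))\phi(t)\le\tau_0w(t).$$
If $t\le0$, this holds because $\phi(t)=|t|w(t)$ and $|t|\le\tau_0$. If
$t\ge0$, the left side is nonpositive, because $F(t)-1$ and $\phi(t)$
both have the sign of $t-\alpha$.

It remains to bound the sum of $\alpha g(t)$ over these pairs. We have
$g=c-\alpha A-2\alpha^2t$, so $[g]\preceq[c]\preceq3I$. Also $g(1)>0$.
Hence that sum is at most $3\alpha|B|$. In all, this group contributes at
most $(\tau_0-1+o(1))|B|$.

\medskip\noindent
{\bf Blocks:\/}
The other off-diagonal terms fall into blocks, formed from two couples or
from a couple and a single point. In both cases
$\eta_x\eta_y\ge L|\sigma|$. By Block Estimate II, each block contributes
at most $\frac74\alpha^2\sum_\ell\ell^2$.

We are summing over ordered pairs, so each line sum $z_P\cdot y$ with
$y\notin P$ occurs twice. By (\ref{frame2}), the blocks contribute at
most $(3.5+o(1))\sum_P\rho_P^2$.

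\medskip\noindent
{\bf The last term:\/}
By Lemma \ref{separation}, it is $o(1)\big(|B|+\sum_P\rho_P^2\big)$.

\medskip
Adding the four groups, we find that
$$0\le-\big(0.3-o(1)\big)\sum_P\rho_P^2-\big(1-\tau_0-o(1)\big)|B|.$$
Far along the sequence, then, $B$ is empty and every $\rho_P$ vanishes.
That is, $X=-X$.

Now $\eta=0$, and (\ref{master}) says that the sum of $Q(t)$ over the
pairs with $y\ne\pm x$ is nonnegative. By central symmetry we may replace
$Q$ with its even part. This is the even part of $h-f$, where
$h=h_1+\phi$ is the quartic that interpolates $f$ at
$-\alpha,-\alpha,0,\alpha,\alpha$.

Regard the even parts of $f$ and $h$ as functions of $u=t^2$. The first
has positive third derivative. The second is the quadratic that
interpolates the first at $0,\alpha^2,\alpha^2$. So the even part of $Q$
is negative on $(-1,1)$, except at $0$ and $\pm\alpha$, where it
vanishes. Hence $t\in\{0,\pm\alpha\}$ whenever $y\ne\pm x$. By Theorem
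\ref{packing}, $X$ has Kerdock type. This contradiction proves Theorem
\ref{energy}.

\section{The Block Estimates}
\label{blocks}

\subsection{Coordinates}

We rescale by writing each entry as $\alpha t$ and dividing both
inequalities by $\alpha^4$. In these units
$$w(t)=(t+1)^2(1-t)\ \ \text{for }t\le1,\qquad \phi(t)=t^4+t^3-t^2-t.$$

Write the diagonal entries of a $2\times2$ block as $d+a\pm p$ and the
other two entries as $d-a\pm q$. After swapping the columns if necessary,
we have $a\ge0$. The total is $\sigma=4d$, and the line sums are the four
numbers $2d\pm p\pm q$. Hence
\begin{equation}
\label{lines}
\sum_\ell\ell^2=4(4d^2+p^2+q^2),\qquad\sum_\ell\ell^4\ge4(p^4+q^4).
\end{equation}
Let $m_j$ be the mean of $(t-d)^j$ over the four entries. Then $m_1=0$,
and
\begin{equation}
\label{moments}
\begin{split}
m_2&=a^2+\tfrac12(p^2+q^2),\qquad m_3=\tfrac32a(p^2-q^2),\\
m_4&=a^4+3a^2(p^2+q^2)+\tfrac12(p^4+q^4).
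\end{split}
\end{equation}

\subsection{Proof of Block Estimate I}

Here $|d|\le1/28$. Put $D=1-d$. The entries are at most $1$, so
$a+|p|\le D$.

We have $\phi(t)+d\,w(t)=-(t-d)w(t)$. Expand $w$ about $d$. The mean of
$\phi+d\,w$ over the block is then
$$\Phi=m_4+(1+3d)m_3-(D^2-4d^2)m_2.$$
By (\ref{moments}),
$$\Phi=-a^2(D^2-a^2)+4d^2a^2+\Lambda_+p^2+\Lambda_-q^2+\tfrac12(p^4+q^4),$$
where
$$\Lambda_\pm=3a^2\pm\tfrac32(1+3d)a-\tfrac12(1-2d-3d^2).$$
In view of (\ref{lines}), it suffices to prove three inequalities:
$$a^2\le\tfrac43,\qquad\Lambda_-\le\tfrac43,\qquad
\Lambda_+p^2-a^2(D^2-a^2)\le\tfrac43p^2.$$

The first is clear, since $a\le29/28$.

For the second, note that $\Lambda_-$ is convex in $a$. It is negative at
$a=0$, and at $a=D$ it equals $1-8d+9d^2<1.3$.

For the third, we may assume that $p\ne0$, so that $a<D$. Then
$$D^2-a^2\ge\frac{D+a}{D-a}\,p^2.$$
If $a\ge D/2$, the fraction is at least $3$, and
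$$\Lambda_+-3a^2\le1+4d-3d^2\le\tfrac87.$$
If $a\le D/2$, the fraction is at least $1$, and
$$\Lambda_+-a^2\le\tfrac12D^2+\tfrac34(1+3d)D
=\tfrac54+\tfrac12d-\tfrac74d^2<1.3.$$
This completes the proof.
\endproof

\subsection{A Model Inequality}

The polynomial that models $Q$ in the rescaled units is
$$Q_0(t)=\phi(t)+t^3-3t=t^4+2t^3-t^2-4t=2+(t+1)^2(t^2-2).$$

\begin{lemma}
\label{model}
Suppose that a block has entries at most $1$, and that
$|\sigma|\sum_tw(t)=0$. Then $\sum_tQ_0(t)\le\frac32\sum_\ell\ell^2$.
\end{lemma}

\startproof
If $\sum_tw(t)=0$, then each entry is $\pm1$, and $Q_0(t)=-2t$ there.
Each line sum is $0$ or $\pm2$. So
$\sum_tQ_0=-2\sigma\le\sum_\ell\ell^2$.

Now let $\sigma=0$. For a $2\times1$ block we have $|t|\le1$ and
$Q_0(t)+Q_0(-t)=2t^2(t^2-1)\le0$. For a $2\times2$ block we have
$0\le a\le1$, $|p|\le1-a$ and $|q|\le1+a$. By (\ref{moments}),
\begin{equation*}
\begin{split}
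\tfrac14\sum_tQ_0&=m_4+2m_3-m_2\\
&\le-a^2(1-a^2)+\big(\tfrac72a^2+2a\big)p^2+\big(\tfrac72a^2-2a\big)q^2.
\end{split}
\end{equation*}
The coefficient of $q^2$ is at most $3/2$.

Since $1+a-(8a-1)(1-a)=2(1-2a)^2$, we have $1-a^2\ge(8a-1)p^2$. So the
first two terms add up to at most $(2a+\frac92a^2-8a^3)p^2$. The
inequality of the means gives $8a^3+\frac12\ge6a^2$. Hence
$$2a+\tfrac92a^2-8a^3\le\tfrac12+2a-\tfrac32a^2<\tfrac32.$$
Now apply (\ref{lines}).
\endproof

\subsection{Proof of Block Estimate II}

In the rescaled units the entries are at most $1+o(1)$, and
$$Q(t)=Q_0(t)-F(t)\phi(t).$$
The function $F$ is positive, increasing and convex, with $F(1)=1$. Lemma
\ref{steep} now says that $F'(1)\ge k\alpha/3$ and that
$F(t)\le2/(k\alpha(1-t))$ for $t<1$. We need four consequences, all valid
far along the sequence.

\begin{enumerate}
\item {\it We have $Q\le Q_0+o(1)$, uniformly.\/}
Outside $(0,1)$ we have $\phi\ge0$, and so $Q\le Q_0$. On $(0,1)$ we have
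$F|\phi|\le8/(k\alpha)$.

\item {\it We have $Q\le2$ on $[-1.1,-0.9]$.\/}
Indeed $Q\le Q_0\le2$ there.

\item {\it We have $Q\le-2$ on $[0.9,1+o(1)]$.\/}
We can write
$$Q+2=(1-F)\phi+(t-1)^2(t+2).$$
For $t\ge1$, use $F-1\ge k\alpha(t-1)/3$ and $\phi\ge4(t-1)$. For
$t\le1$, convexity and $F(0.9)\le1/2$ give $1-F\ge5(1-t)$, while
$\phi\le-3(1-t)$.

\item {\it We have $Q(t)\le-(4-F(0))\,t$ on $[-0.1,0.1]$.\/}
By convexity, $0\le F'\le F(0.5)/0.4=o(1)$ on this interval. So
$$Q(t)+(4-F(0))\,t=-(1-F(0))(t^2-t^3-t^4)+t^3+o(1)\,t^2\le0.$$
\end{enumerate}

We must prove that $\sum_tQ\le L|\sigma|\sum_tw+\frac74\sum_\ell\ell^2$.
Fix a small constant $\gamma\le1/40$. We distinguish three cases.

\medskip\noindent
{\bf Case 1: the least entry $t_0$ is at most $-10$.\/}
Then $|\sigma|\ge|t_0|/2$ and $w(t_0)\ge|t_0|^3/2$. By Item 1,
$Q(t)\le2t_0^4$ for every entry $t$. So $L=32$ suffices.

\medskip\noindent
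{\bf Case 2: every line sum is at most $\gamma$ in absolute value.\/}
Let $b$ be the absolute value of one entry. Half of the entries lie
within $2\gamma$ of $b$, and the other half lie within $2\gamma$ of $-b$.
\begin{itemize}
\item If $b\le0.05$, then Item 4 gives $\sum_tQ\le4|\sigma|$. Each
$w(t)$ exceeds $1/2$, so $L=4$ suffices.
\item If $b\ge0.95$, then Items 2 and 3 give $\sum_tQ\le0$.
\item Otherwise $Q_0(b)+Q_0(-b)=2b^2(b^2-1)$ is negative and bounded away
from $0$. By Item 1 and continuity, $\sum_tQ\le0$ if $\gamma$ is small
enough.
\end{itemize}

\noindent
{\bf Case 3: all entries exceed $-10$, and $\sum_\ell\ell^2\ge\gamma^2$.\/}
Suppose that no $L$ works. Then there are failing blocks, arbitrarily far
along the sequence, for values of $L$ tending to infinity. A subsequence
of them converges to a block with entries in $[-10,1]$.

By Item 1 the sums $\sum_tQ$ are bounded above. So the limit block has
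$|\sigma|\sum_tw=0$. By Item 1 again, it also has
$$\sum_tQ_0\ge\frac74\sum_\ell\ell^2>0.$$
This contradicts Lemma \ref{model}, and the proof is complete.
\endproof

\section{References}

\begin{description}
\item[{[ABS]}] K. Abdukhalikov, E. Bannai and S. Suda, {\it Association
schemes related to universally optimal configurations, Kerdock codes and
extremal Euclidean line-sets\/}, J. Combin. Theory Ser. A {\bf 116}
(2009) 434--448.

\item[{[BV]}] C. Bachoc and F. Vallentin, {\it New upper bounds for
kissing numbers from semidefinite programming\/}, J. Amer. Math. Soc.
{\bf 21} (2008) 909--924.

\item[{[CCKS]}] A. R. Calderbank, P. J. Cameron, W. M. Kantor and
J. J. Seidel, {\it ${\mathbb Z}_4$-Kerdock codes, orthogonal spreads, and
extremal Euclidean line-sets\/}, Proc. London Math. Soc. {\bf 75} (1997)
436--480.

\item[{[CK]}] H. Cohn and A. Kumar, {\it Universally optimal distribution
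of points on spheres\/}, J. Amer. Math. Soc. {\bf 20} (2007) 99--148.

\item[{[CLL]}] H. Cohn, D. de Laat and N. Leijenhorst, {\it Optimality of
spherical codes via exact semidefinite programming bounds\/},
arXiv:2403.16874.

\item[{[CW]}] H. Cohn and J. Woo, {\it Three-point bounds for energy
minimization\/}, J. Amer. Math. Soc. {\bf 25} (2012) 929--958.

\item[{[K]}] A. M. Kerdock, {\it A class of low-rate nonlinear binary
codes\/}, Information and Control {\bf 20} (1972) 182--187.

\item[{[KLT]}] L. Kryvonos, L. Liehr and M. A. Taylor, {\it Energy
minimization for eight points on the sphere\/}, arXiv:2609.22077.

\item[{[L]}] V. I. Levenshtein, {\it Universal bounds for codes and
designs\/}, in Handbook of Coding Theory, Elsevier (1998) 499--648.

\item[{[MS]}] F. J. MacWilliams and N. J. A. Sloane, {\it The Theory of
Error-Correcting Codes\/}, North-Holland (1977).

\item[{[S1]}] R. E. Schwartz, {\it The $5$-electron case of Thomson's
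problem\/}, arXiv:1001.3702.

\item[{[S2]}] R. E. Schwartz, {\it Divide and conquer: a distributed
approach to five point energy minimization\/}, arXiv:2301.05090.

\item[{[Sh]}] L. Shen, {\it On the seven-particle clusters of
Lennard-Jones and Thomson\/}, arXiv:2611.09925.

\item[{[Y]}] V. A. Yudin, {\it Minimum potential energy of a point system
of charges\/}, Discrete Math. Appl. {\bf 3} (1993) 75--81.
\end{description}

\end{document}
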